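\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\fy}{\varphi}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}

\begin{document}

\title[Universal blow-up for critical exponential waves]{Universality of blow-up for the $2d$ energy-critical wave equation with exponential nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a smooth solution of $u_{tt}-\Delta u=e^u$ in $1+2$ dimensions, the planar member of the family of focusing energy-critical wave equations. We prove that every singularity which forms at the first blow-up time $T_*$ has the profile of the ODE solution $\log(2/(T_*-t)^2)$, and lies on a spacelike $C^{1,\alpha}$ piece of the blow-up surface along which the ODE asymptotics hold. There is no assumption of symmetry, smallness or monotonicity, and no a priori bound. In particular, neither type-II nor nontrivial discretely self-similar blow-up occurs at the first blow-up time. We also show that the points of ODE type determine the whole blow-up surface. The proof rests on a monotonicity formula whose dissipation is located outside the backwards light cone. The classification is false for this nonlinearity in every higher dimension.
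\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setting of the problem}

This paper concerns the Cauchy problem in $\R^{1+2}$
\begin{equation}\label{u eq}
u_{tt}-\Delta u-e^u=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1)\in C^\infty\times C^\infty(\R^2).
\end{equation}
The energy of a solution in a disc $B$ is
\begin{equation}\label{E def}
E(t;B):=\int_B\Big[\frac12\big(u_t^2+|\na u|^2\big)-e^u\Big](t,x)\,dx .
\end{equation}
Both the equation and the energy are preserved by the scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto u(t/\la,x/\la)-2\log\la ,
\end{equation}
and it is in this sense, rather than that of Trudinger--Moser growth, that we call \eqref{u eq} \emph{energy-critical}. It is the two dimensional form of
\begin{equation}\label{U eq}
U_{tt}-\Delta U-|U|^{\frac4{d-2}}U=0,\qquad x\in\R^d,\quad d\ge3 .
\end{equation}
Indeed, if $U>0$ solves \eqref{U eq} and $e^u=\frac4{d-2}U^{4/(d-2)}$, then $\Box u+\frac{d-2}4(u_t^2-|\na u|^2)=e^u$, which is \eqref{u eq} when $d=2$. The part of the Aubin--Talenti ground state is played by the Liouville bubble $W(x)=-2\log(1+|x|^2/8)$.

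By finite speed of propagation, the maximal solution of \eqref{u eq} is defined on a set
\[
\Omega=\{(t,x)\mid 0\le t<T(x)\},
\]
where either $T\equiv\infty$, or $T$ is positive and $1$-Lipschitz. In the second case we say that $u$ \emph{blows up}, and we call the graph of $T$ the \emph{blow-up surface}. The basic example is the ODE solution $\log(2/(T_*-t)^2)$, together with its Lorentz transforms.

\bigskip

Singularities of \eqref{U eq} are said to be of type II if the solution stays bounded in $\dot H^1\times L^2$, and of type I if this norm tends to infinity. Type-II solutions exist \cite{KST,HR}, and much is known about them. In the radial case they decompose into rescaled ground states and radiation. This was proved for $d=3$ by Duyckaerts, Kenig and Merle \cite{DKM}. For $d=4$ it was proved along a sequence of times by C\^ote, Kenig, Lawrie and Schlag \cite{CKLS}, and for all times in \cite{DKMM}; see \cite{JL} for all $d\ge4$. Without symmetry, a decomposition along a sequence of times was obtained in \cite{DJKM}, while \cite{CHS} shows, for a global solution, that the profiles may depend on the sequence.

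Far less is known about the remaining singularities. The computations of Bizo\'n, Chmaj and Tabor \cite{BCT} indicate that generic blow-up follows the ODE. This behavior is known to be stable; see \cite{DS,Don} and the recent work \cite{KaL}. The natural question is whether it is \emph{universal}: apart from bubbling, can a solution of an energy-critical wave equation first become singular in any other way?

For powers $p\le1+\frac4{d-1}$, that is, up to the conformal exponent, large solutions can be studied by means of the Lyapunov functional of Antonini and Merle \cite{AM}. With it, Merle and Zaag determined the blow-up rate \cite{MZ1,MZ2}, and for $d=1$ the profile \cite{MZ3}. Energy-critical equations are superconformal, and this functional is then no longer monotone. Even in the superconformal, energy-subcritical range, the general results \cite{KSV,HZ1,HZ2} are upper bounds which do not reach the ODE rate; see also the conditional result \cite{Kaa}. Caffarelli and Friedman \cite{CF} obtained a $C^1$ spacelike blow-up surface for power-like nonlinearities and $d\le3$, but under sign conditions on the data which make the solution monotone.

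The situation for the nonlinearity $e^u$ is parallel. The conformal case is $d=1$. There the blow-up curve and rate were determined by Godin \cite{Go} and by Azaiez, Masmoudi and Zaag \cite{AMZ}. In higher dimensions, Kichenassamy and Littman \cite{KiL} constructed solutions with a prescribed spacelike blow-up surface, and Kichenassamy \cite{Ki} proved that the ODE solution is stable under small smooth perturbations.

\subsection{Statements of the results}

We answer the question above for \eqref{u eq}, for arbitrary smooth data. The following terminology will be convenient.

\begin{defn}\label{ode def}
We call $x_0\in\R^2$ an \emph{ODE point} if, in some neighborhood of $x_0$, the function $T$ is of class $C^{1,\alpha}$ for some $\alpha>0$, $|\na T|<1$, and uniformly in $x$,
\begin{equation}\label{ode asymp}
(T(x)-t)^2e^{u(t,x)}\to2\big(1-|\na T(x)|^2\big)\quad\text{as }t\nearrow T(x).
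\end{equation}
The open set of ODE points is denoted by $\RR$.
\end{defn}

We begin with the first blow-up time.

\begin{thm}[First singularities]\label{first}
Let $u$ be a solution of \eqref{u eq} which blows up, and suppose that $T_*:=\inf T$ is attained. Then every point of $\Sigma:=\{x\mid T(x)=T_*\}$ is an ODE point. For every compact set $K\subset\R^2$ which meets $\Sigma$,
\begin{equation}\label{unif}
\sup_{x\in K}\Big|(T_*-t)^2e^{u(t,x)}-2\Big(\frac{T_*-t}{T(x)-t}\Big)^2\Big|\to0\quad\text{as }t\nearrow T_*,
\end{equation}
and hence $(T_*-t)^2\max_Ke^{u(t)}\to2$. Moreover, $\|u_t(t)\|_{L^2(V)}\to\infty$ for every neighborhood $V$ of a point of $\Sigma$.
\end{thm}

The infimum is attained for periodic data and for compactly supported data. The last assertion rules out type-II blow-up, although the static solutions $W$ are present at all scales. Theorem \ref{first} comes from a local, Lorentz invariant statement.

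\begin{thm}[Points with spacelike support]\label{main}
Let $u$ be a solution of \eqref{u eq} which blows up. Suppose that there are $\ell\in\R^2$ with $|\ell|<1$, and $A\ge0$, such that
\begin{equation}\label{support}
T(x)\ge T(x_0)+\ell\cdot(x-x_0)-A|x-x_0|^2
\end{equation}
for all $x$ near $x_0$. Then $x_0$ is an ODE point.
\end{thm}

There are enough such points to recover the maximal domain of existence.

\begin{thm}[Structure of the blow-up surface]\label{structure}
Let $u$ be a solution of \eqref{u eq} which blows up. Then $\RR\neq\varnothing$ and
\begin{equation}\label{T formula}
T(x)=\inf_{y\in\RR}\big(T(y)+|x-y|\big)\qquad\forall\,x\in\R^2 .
\end{equation}
Thus each point of the blow-up surface either lies over $\overline\RR$, or is the future endpoint of a null segment which is contained in the surface and starts over $\overline\RR$. In particular, every non-characteristic point is a limit of ODE points.
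\end{thm}

As usual, $x$ is non-characteristic if $T(y)\ge T(x)-\delta|x-y|$ near $x$ for some $\delta<1$. Finally, the critical dimension is the last one in which the classification holds.

\begin{thm}[Supercritical dimensions]\label{d3}
Let $d\ge3$. There is a smooth solution of $u_{tt}-\Delta u=e^u$ on $[0,1)\times\R^d$ for which $(1-t)^2e^{u(t,0)}$ is a constant larger than $2$.
\end{thm}

\subsection{Remarks on the proofs}

Our starting point is the treatment of the self-similar region in \cite{CKLS}, which adapts the wave map arguments of \cite{CTZ,STZ} to a focusing equation. There the type-II bound makes the solution small on the mantle of the backwards light cone. The flux is then positive, and the energy in the cone is monotone. Without an a priori bound the flux has no sign. Its density vanishes identically on the ODE solution, and takes both signs on nearby solutions.

We replace smallness by the fact that the solution exists \emph{outside} the cone up to the blow-up time. Put the singularity at the origin, write $u=\log(2/t^2)+w$, and parametrize the exterior of the cone by $r=e^\s$, $t=-r\cos\te$. Let $H(\s,\te)$ be the energy in the disc of radius $r$ at time $t$, plus $4\pi$ times the mean $\bar w$ of $w$ on its boundary. We will see that
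\begin{equation}\label{intro id}
\cos^2\te\ \p_\s\big(H-2\pi\bar w_\s\big)+2\pi\big(\p_\te-2\cot\te\,\p_\s\big)\big(\cos^2\te\ \bar w_\te\big)=\cos^2\te\ D,
\end{equation}
where $D$ is half the integral over the circle of $w_\s^2+w_\te^2+w_\fy^2$. Formally, therefore, the integral of $\cos^2\te\,(H-2\pi\bar w_\s)\,d\te$ along the curve $r\sin^2\te=e^\xi$ is monotone in $\xi$, and it is constant only if $w$ is constant outside the cone. This is the main new idea of the paper. As in the concavity method of Levine \cite{Le}, the potential energy is eliminated by means of the equation. For $e^u$ this takes only a linear average of the solution, of the kind used by Glassey \cite{Gl}.

Section \ref{prelim} collects the linear estimates and some crude bounds. It also gives a lower bound for $H$ at a singular point, by energy trapping in the spirit of \cite{KM}. The constant $4\pi$ in the definition of $H$ is dictated by the flux, and it is exactly the sharp constant in the relevant Moser--Onofri inequality.

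In Section \ref{ext} we use \eqref{intro id} to show that $w$ tends to zero outside the cone. In Section \ref{int} we carry this information into the cone, using the convexity of the nonlinearity, and improve it to convergence in $C^2$.

Section \ref{proofs} contains the proofs of Theorems \ref{first}--\ref{structure}. Once $u$ is close to the ODE solution, it is monotone in a wide cone of directions. This is the situation of Caffarelli and Friedman \cite{CF}, from whom we borrow the use of positivity, the semiconvexity, and the passage to a blow-up limit. Theorem \ref{d3} is proved in the Appendix.

\begin{rem}
We do not settle the corresponding question for \eqref{U eq}. There the potential energy has to be eliminated with the multiplier $\psi=r^{(d-2)/2}U$. This produces a term $\cot\te\,\psi_\s\psi_\te$, which we cannot control near the cone. For \eqref{u eq}, we do not know whether $\RR$ is always the whole plane.
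\end{rem}

\subsection{Notation}
We write $\Box=\p_t^2-\Delta$, and $B_r$ for the disc of radius $r$ about the origin. Polar coordinates are $(r,\fy)$, and $\bar f(r)=\frac1{2\pi}\int_0^{2\pi}f\,d\fy$. We set $f_\pm=\max(\pm f,0)$ and
\[
h(z):=e^z-1-z\ge0 .
\]
Constants may depend on the solution unless they are called absolute.

\section{Preliminaries}\label{prelim}

\subsection{Linear theory and continuation}

The forward fundamental solution is
\[
G(t,x)=\frac1{2\pi}(t^2-|x|^2)^{-1/2}\,\mathbf 1_{|x|<t}\ \ge0 .
\]
Let $\phi$ be smooth on a backwards light cone with base in $\{t=t_0\}$, and let $\phi_L$ be the free wave with the same data on the base. Then
\begin{equation}\label{duhamel}
\phi(t)=\phi_L(t)+\int_{t_0}^tG(t-t')*\Box\phi(t')\,dt',
\end{equation}
and by Poisson's formula,
\begin{equation}\label{poisson}
|\phi_L(t)|\le\|\phi(t_0)\|_\infty+(t-t_0)\big(\|\na\phi(t_0)\|_\infty+\|\phi_t(t_0)\|_\infty\big).
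\end{equation}
We have $\|G(t)\|_{L^1}=t$ and $\|G(t)\|_{L^{3/2}}=Ct^{1/3}$. Moreover, if $t,t'\ge0$ and $|t-t'|+|y|\le\delta$, then
\begin{equation}\label{G diff}
\|G(t',\cdot+y)-G(t)\|_{L^{3/2}}\le C(t+\delta)^{1/6}\delta^{1/6}.
\end{equation}
This is clear if $\delta\ge t/10$. Otherwise we scale to $t=1$. The annulus $||x|-1|\le4\delta$ contributes $O(\delta^{1/4})$ to the integral of the $\frac32$-th power. By the mean value theorem, its complement contributes $O(\delta^{3/2}\int_\delta^1z^{-9/4}dz)=O(\delta^{1/4})$.

\begin{lem}\label{positivity}
Let $\phi$ be smooth on a compact backwards light cone, and suppose $\Box\phi\ge V\phi$ with $V\ge0$ continuous. If $\phi_L\ge0$ on the cone, then $\phi\ge\phi_L$.
\end{lem}

\begin{proof}
By \eqref{duhamel}, $n(t)=\sup\phi_-(t)$ satisfies $n(t)\le C\int_{t_0}^tn$. So $n=0$, and a second use of \eqref{duhamel} gives the result.
\end{proof}

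For $p=(t_p,x_p)$ with $t_p>0$, let $K^\circ(p)=\{0\le t<t_p-|x-x_p|\}$. The set $\Omega$ is by definition the union of those cones $K^\circ(p)$ on which \eqref{u eq} has a smooth solution.

\begin{lem}\label{cont}
If $K^\circ(p)\subset\Omega$ and $u$ is bounded above on $K^\circ(p)$, then $p\in\Omega$.
\end{lem}

\begin{proof}
Suppose $u\le N$ on $K^\circ(p)$. Replace $e^u$ by a smooth function which agrees with it for $u\le N+1$ and is constant for large $u$. The modified problem has a global smooth solution, which equals $u$ on $K^\circ(p)$ by uniqueness. By continuity it is at most $N+1$ on a slightly larger cone, and it solves \eqref{u eq} there.
\end{proof}

We also record the local energy identity. For a differentiable radius $R(t)$,
\begin{equation}\label{flux}
\frac d{dt}E(t;B_{R(t)})=\int_{\p B_{R(t)}}\Big[u_tu_r+R'(t)\Big(\frac12|\na_{t,x}u|^2-e^u\Big)\Big].
\end{equation}

\subsection{Two inequalities for the exponential}

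Onofri's inequality \cite{On} states that for all $V\in H^1(\mathbb S^2)$,
\[
\log\Big(\frac1{4\pi}\int_{\mathbb S^2}e^V\Big)\le\frac1{4\pi}\int_{\mathbb S^2}V+\frac1{16\pi}\int_{\mathbb S^2}|\na V|^2 .
\]
We need the following well-known consequence.

\begin{lem}\label{onofri}
There is an absolute constant $C$ such that for all $r>0$ and $\Phi\in H^1(B_r)$,
\[
4\pi\log\int_{B_r}e^\Phi\le\frac12\int_{B_r}|\na\Phi|^2+4\pi\big(\bar\Phi(r)+2\log r\big)+C.
\]
\end{lem}

\begin{proof}
By scaling we may take $r=1$. Let $q=2\log(1+|x|^2)$ and $d\nu=\pi^{-1}e^{-q}dx$. Extend $V=\Phi+q$ to the plane by inversion in the unit circle. After stereographic projection, Onofri's inequality reads
\[
\log\Big(\frac2\pi\int_{B_1}e^\Phi\Big)\le2\int_{B_1}V\,d\nu+\frac1{8\pi}\int_{B_1}|\na V|^2 .
\]
Since $\Delta q=8e^{-q}$ and $q_r(1)=2$, we have $\frac1{4\pi}\int_{B_1}\na\Phi\cdot\na q=\bar\Phi(1)-2\int_{B_1}\Phi\,d\nu$. The lemma follows on expanding the square.
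\end{proof}

In particular, on a bounded smooth planar domain, if $\Phi_n$ is bounded in $H^1$ then $e^{\Phi_n}$ is bounded in every $L^p$, $p<\infty$. If also $\Phi_n\to0$ in measure, then $e^{\Phi_n}\to1$ in every such $L^p$.

\begin{lem}\label{test}
Suppose $\Box v=e^v$ and $v\ge-L$ on $Q=\{|t|\le1,\ |x|\le1\}$, where $L\ge0$. Then $\iint_{\frac12Q}e^v\le C(1+L)$ with $C$ absolute.
\end{lem}

\begin{proof}
Let $\zeta$ be a cutoff in $Q$ which equals $1$ on $\frac12Q$. Since $|v|\le L+2e^{v/2}$,
\[
\iint\zeta^4e^v=\iint v\,\Box(\zeta^4)\le C\iint\zeta^2|v|\le CL+C\Big(\iint\zeta^4e^v\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Normalization of the singular point}\label{normal}

Assume \eqref{support}. Translate $(T(x_0),x_0)$ to the origin, and apply the Lorentz transformation which takes the plane $t=\ell\cdot x$ to $t=0$. Near the origin, $\Omega$ then contains $\{t<-A'(t^2+|x|^2)\}$ for some $A'$. It therefore contains $\{-\delta\le t<0,\ |x|\le|t|^{2/3}\}$ for small $\delta$. Using \eqref{scaling} and Lemma \ref{cont}, we arrive at the following hypothesis, which is in force until the end of Section \ref{int}.

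\medskip
\noindent\textbf{(H)} \emph{The function $u$ is a smooth solution of $\Box u=e^u$ on}
\[
\DD:=\{-1\le t<0,\ |x|\le10|t|^{2/3}\},
\]
\emph{and it is not bounded above on the cone $\{-1\le t<0,\ |x|\le|t|\}$.}
\medskip

We write $\tau=-t$ and define
\begin{equation}\label{w def}
w:=u-\log\frac2{t^2},\qquad w_\la(t,x):=w(\la t,\la x),\qquad m(\tau):=\int_{B_\tau}e^{u(-\tau,x)}\,dx .
\end{equation}
Both $w$ and $w_\la$ solve
\begin{equation}\label{w eq}
\Box w=\frac2{t^2}(e^w-1).
\end{equation}

\begin{lem}\label{crude}
Let $L(\tau)=\log(2/\tau)$. Then $w\ge-CL(\tau)$ on $\DD$, and
\begin{gather}
\int_{-2\tau}^{-\tau}\int_{B_R}e^w\,dx\,dt\le C\tau R^2L(\tau)\qquad\text{if }0<\tau\le\tfrac14,\quad\tau\le R\le6\tau^{2/3},\label{crude mass}\\
\int_\tau^1m(\tau')\frac{d\tau'}{\tau'}\le CL(\tau)\qquad\text{if }0<\tau\le1 .\label{av mass}
\end{gather}
\end{lem}

\begin{proof}
The set $\DD$ contains the backwards light cone of each of its points, down to $t=-1$. Thus \eqref{duhamel} gives $u\ge u_L\ge-C$, which is the first bound. Next, if $\tau\le\frac12$ and $|x_1|\le6\tau^{2/3}$, the cylinder of radius and half-height $\tau/4$ centered at $(-\tau,x_1)$ lies in $\DD$. By Lemma \ref{test} and scaling, the integral of $e^w$ over the concentric cylinder of half the size is at most $C\tau^3L(\tau)$. A covering argument gives \eqref{crude mass}.

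For \eqref{av mass}, use \eqref{crude mass} and $w\le e^w$ to choose $\tau_1\in[\tau/4,\tau/2]$ such that the mean of $u(-\tau_1)$ over $B_{3\tau_1}$ is at most $CL(\tau)$. Let $\tau'\ge2\tau_1$ and $|y|\le\tau'$. The disc of radius $\tau_1$ centered at $2\tau_1y/\tau'$ lies in $B_{3\tau_1}$, and $G(\tau'-\tau_1,x-y)\ge1/(2\pi\tau')$ for $x$ in this disc. By \eqref{duhamel}, the same mean is therefore at least
\[
-C+\frac1{18\pi}\int_{2\tau_1}^1m(\tau')\frac{d\tau'}{\tau'} .\qedhere
\]
\end{proof}

\subsection{Trapping of the energy}

The next lemma is the only place in Sections \ref{prelim}--\ref{int} where we use that $u$ is unbounded.

\begin{lem}\label{trap}
For all $r\in(0,1]$,
\[
H_0(r):=E(-r;B_r)+4\pi\bar w(-r,r)\ge-C-m(r).
\]
\end{lem}

\begin{proof}
For $t\in[-r,0)$ and $x\in B_r$, set
\[
\Phi^t(x):=u\big(\min(t,-|x|),x\big),\qquad M(t):=\int_{B_r}e^{\Phi^t}.
\]
Thus $\Phi^t$ records $u$ on the section of the cone at time $t$ and on the mantle below it. Its boundary values do not depend on $t$, the function $M$ is continuous, and $M(-r)=m(r)$. Integrating \eqref{flux} with $R(t)=-t$, we get
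\begin{equation}\label{cone en}
\frac12\int_{B_r}|\na\Phi^t|^2+\frac12\int_{B_{|t|}}u_t^2(t)=E(-r;B_r)+M(t).
\end{equation}
Lemma \ref{onofri} then yields, with an absolute constant $C_0$,
\begin{equation}\label{trap ineq}
4\pi\log M(t)\le H_0(r)+M(t)+C_0 .
\end{equation}
If $m(r)\ge1$, we take $t=-r$ and are done. Otherwise we claim that $H_0(r)\ge-1-C_0$. If not, \eqref{trap ineq} shows that $M$ never equals $1$, so $M<1$ on $[-r,0)$. By \eqref{cone en}, $\Phi^t$ is then bounded in $H^1(B_r)$, and hence $\|e^{u(t)}\|_{L^3(B_{|t|})}$ is bounded. Since $\|G(t)\|_{L^{3/2}}\le C$ for $t\le1$, \eqref{duhamel} shows that $u$ is bounded on the cone. This contradicts (H).
\end{proof}

\section{The exterior region: a monotonicity formula}\label{ext}

In this section we show that, outside the backwards light cone, $u$ approaches the ODE solution in the energy norm.

\begin{thm}\label{ext thm}
Assume \textup{(H)}. Then $w_\la\to0$ in $H^1_{\mathrm{loc}}(\{-|x|<t<0\})$ as $\la\to0$.
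\end{thm}

\subsection{The basic identities}

In the exterior region we use the coordinates $(\s,\te,\fy)$ given by
\[
r=e^\s,\qquad t=-r\cos\te,\qquad 0<\te<\tfrac\pi2 .
\]
The mantle of the cone is $\te=0$, and the blow-up time is $\te=\frac\pi2$. We have
\[
r\p_t=\frac1{\sin\te}\,\p_\te,\qquad r\p_r=\p_\s+\cot\te\,\p_\te ,
\]
so that \eqref{w eq} becomes
\begin{equation}\label{w polar}
w_{\te\te}-2\cot\te\,w_{\s\te}-w_{\s\s}-w_{\fy\fy}=\frac2{\cos^2\te}(e^w-1).
\end{equation}
Define
\[
H(\s,\te):=E(t;B_r)+4\pi\bar w(t,r),\qquad D(\s,\te):=\frac12\int_0^{2\pi}\big(w_\s^2+w_\te^2+w_\fy^2\big)\,d\fy .
\]
Note that $H(\s,0)=H_0(e^\s)$.

\begin{lem}\label{ids}
We have
\begin{align}
\p_\s H&=D+4\pi\tan\te\ \bar w_\te-\frac2{\cos^2\te}\int_0^{2\pi}(e^w-1)\,d\fy,\label{H sigma}\\
\p_\te H&=\int_0^{2\pi}\big[\cot\te\ w_\te^2+w_\te(w_\s+4)+2\tan\te\ w_\s\big]\,d\fy.\label{H theta}
\end{align}
\end{lem}

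\begin{proof}
By \eqref{flux}, and since $u_\s=r(u_r-\cos\te\,u_t)$ and $u_\te=r\sin\te\,u_t$,
\[
\p_\s E=\int r^2\Big[\frac12|\na_{t,x}u|^2-\cos\te\,u_tu_r-e^u\Big]d\fy=\int\Big[\frac12(u_\s^2+u_\te^2+u_\fy^2)-r^2e^u\Big]d\fy,
\]
and $\p_\te E=\int u_\te\,ru_r\,d\fy$. Now substitute
\[
u_\s=w_\s-2,\quad u_\te=w_\te+2\tan\te,\quad ru_r=w_\s+\cot\te\,w_\te,\quad r^2e^u=\frac{2e^w}{\cos^2\te},
\]
and use $H=E+2\int w\,d\fy$.
\end{proof}

We eliminate the nonlinear term from \eqref{H sigma} by means of \eqref{w polar}. With the divergence-free vector field $X:=\p_\te-2\cot\te\,\p_\s$, the result is
\begin{equation}\label{mono}
\cos^2\te\ \p_\s\big(H-2\pi\bar w_\s\big)+2\pi X\big(\cos^2\te\ \bar w_\te\big)=\cos^2\te\ D .
\end{equation}
The function
\[
\xi:=\s+2\log\sin\te
\]
satisfies $X\xi=0$. Cutoffs which depend on $\xi$ therefore do not see the singularity of $X$ on the cone.

Next, completing the square in $w_\te$ shows that the integrand in \eqref{H theta} is at least $-\tan\te\,(\frac14w_\s^2+4)$. Together with Lemma \ref{trap}, this gives
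\begin{equation}\label{H lower}
H_-(\s,\te)\le C+m(e^\s)+8\pi|\log\cos\te|+Y(\s,\te),\qquad Y:=\frac12\int_0^\te\tan\te'\,D(\s,\te')\,d\te' .
\end{equation}

Finally, we localize to $\DD$. Put $\kappa:=r\tau^{-2/3}=r^{1/3}(\cos\te)^{-2/3}$ and
\[
\chi:=\chi_1(\kappa)\chi_2(r).
\]
Here $\chi_1,\chi_2$ are smooth and nonincreasing, $\chi_1$ passes from $1$ to $0$ on $[2,3]$, and $\chi_2$ does so on $[\frac18,\frac14]$. Then $\chi$ is nonincreasing in both $\s$ and $\te$. For each $\te_1<\frac\pi2$ it equals $1$ on $\{\te\le\te_1\}$ once $\s$ is sufficiently negative. We abbreviate
\[
d\omega:=\cos^2\te\,d\s\,d\te .
\]
Since $\int_{\te'}^{\pi/2}\cos^2\te\,d\te\le2\cos^3\te'$ and $\chi$ is monotone in $\te$, Fubini's theorem gives, for each $\s$,
\begin{equation}\label{Y bound}
\int_0^{\pi/2}\chi^2\,Y\cos^2\te\,d\te\le\int_0^{\pi/2}\chi^2D\,\sin\te\,\cos^2\te\,d\te .
\end{equation}

The main estimate of the paper is the following.

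\begin{prop}\label{diss}
Assume \textup{(H)}. Then $\displaystyle\iint\chi^2D\,d\omega<\infty$.
\end{prop}

Before proving it, we show how it gives Theorem \ref{ext thm}.

\begin{proof}[Proof that Proposition \ref{diss} implies Theorem \ref{ext thm}]
Let $\la_n\to0$. Let $w_n$, $H_n$, $D_n$ be the translates of $w$, $H$, $D$ by $\log\la_n$ in $\s$, so that $w_n=w_{\la_n}$. Then $D_n\to0$ in $L^1_{\mathrm{loc}}(\R\times(0,\frac\pi2))$. By Poincar\'e's inequality there are constants $c_n$ with $w_n-c_n\to0$ in $H^1_{\mathrm{loc}}$. We must show that $c_n\to0$.

Fix $\psi\in C^\infty_0((0,1))$ with $\int\psi=1$, and set
\[
k_n(\te):=\int\psi(\s)\,\p_\s H_n(\s,\te)\,d\s,\qquad\te\in I:=[\tfrac\pi6,\tfrac\pi3].
\]
By \eqref{H theta}, $k_n'=-\int\psi'\,\p_\te H_n\,d\s\to0$ in $L^1(I)$. By \eqref{mono}, $k_n\to0$ as distributions. Hence $k_n\to0$ uniformly on $I$. Choose $\te_n\in I$ such that
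\[
\int_0^1\Big(D_n+\int_0^{2\pi}|w_n-c_n|^2d\fy\Big)(\s,\te_n)\,d\s\to0 .
\]
On the annulus $\{\te=\te_n,\ 0<\s<1\}$, identity \eqref{H sigma} now gives $\iint\psi\,e^{w_n}d\fy\,d\s\to2\pi$. On the other hand, $\iint\psi\,e^{w_n-c_n}d\fy\,d\s\to2\pi$ by the remark after Lemma \ref{onofri}. Therefore $c_n\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{diss}}

We first put \eqref{mono} in an integrated form.

\begin{lem}\label{integrated}
Let $g:(-\infty,0]\to[0,1]$ be smooth and vanish near $-\infty$. Then, with $C$ independent of $g$,
\begin{equation}\label{int ineq}
\iint\chi^2\Big[\frac12g^2(\xi)\,D+(g^2)'(\xi)\,H\Big]d\omega\le C\Big(1+\int_{-\infty}^0(g')^2\Big).
\end{equation}
\end{lem}

\begin{proof}
The function $\eta=\chi\,g(\xi)$ has compact support in $\R\times(0,\frac\pi2)$. Multiplying \eqref{mono} by $\eta^2$ and integrating by parts, we find
\begin{equation}\label{by parts}
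\iint\chi^2\big[g^2D+(g^2)'H\big]d\omega=\iint\Big[|(\chi^2)_\s|\,g^2H+4\pi\eta\big(\eta_\s\bar w_\s-g\,(X\chi)\,\bar w_\te\big)\Big]d\omega .
\end{equation}
We estimate the right-hand side from above.

The part of the support of $\chi$ where $r\ge\frac18$ corresponds to a compact subset of $\DD$. There $H$, $\bar w_\s$ and $\bar w_\te/\sin\te=r\bar w_t$ are bounded, so the integrand is $O(1+|g'(\xi)|)$.

Where $r\le\frac18$, the derivatives of $\chi$ are supported in $Z:=\{r\le\frac18,\ 2\le\kappa\le3\}$. On $Z$ we have $\cos\te=r^{1/2}\kappa^{-3/2}\le\frac18$. Hence $Z$ has finite measure for $d\s\,d\te$, and $|\chi_\s|+\cos\te\,|X\chi|\le C$. Since $\pi(\bar w_\s^2+\bar w_\te^2)\le D$, the terms in \eqref{by parts} which contain $\bar w$ contribute at most
\[
\frac12\iint\eta^2D\,d\omega+8\pi\iint_{r\le1/8}\big(\eta_\s^2+|X\chi|^2\big)d\omega\le\frac12\iint\eta^2D\,d\omega+C\Big(1+\int(g')^2\Big).
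\]

It remains to check that $\iint_ZH_+\,d\omega<\infty$. In the variables $(\tau,\kappa)$ we have $\cos\te=\tau^{1/3}/\kappa$, and $d\omega\simeq d\tau\,d\kappa$ on $Z$. For $\kappa\ge2$ the circle $r=\kappa\tau^{2/3}$ contracts with speed $\frac23\kappa\tau^{-1/3}\ge1$. So \eqref{flux} gives, for $\tau\le\frac14$,
\[
E(-\tau;B_{\kappa\tau^{2/3}})\le C+\int_\tau^{1/4}2s^{-1/3}\int_{\p B_{\kappa s^{2/3}}}e^{u(-s)}\,ds .
\]
Integrating in $\kappa$ and using \eqref{crude mass} on dyadic time intervals,
\[
\int_2^3E(-\tau;B_{\kappa\tau^{2/3}})_+\,d\kappa\le C+2\int_\tau^{1/4}\int_{B_{3s^{2/3}}}e^{u(-s)}dx\,\frac{ds}s\le C\tau^{-2/3}L(\tau),
\]
which is integrable in $\tau$. Also $\bar w_+\le\overline{e^w}$, so \eqref{crude mass} gives $\int_\tau^{2\tau}\int_2^3\bar w_+\,d\kappa\,d\tau'\le C\tau L(\tau)$. This is summable over dyadic $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diss}]
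Fix a smooth nondecreasing function $\gamma$ which passes from $0$ to $1$ on $[0,1]$. Let $0<\e\le\frac14$.

\medskip
\noindent\textbf{Step 1:} We claim that
\begin{equation}\label{abel}
\mathcal I_\e:=\iint e^{\e\xi}\chi^2D\,d\omega\le C+2\e\iint e^{\e\s}\chi^2H_-\,d\omega<\infty,
\end{equation}
with $C$ independent of $\e$. By the definition of $H$ and the lower bound for $w$, we have $H_-\le\int_{B_r}e^u+CL(\tau)$. For fixed $\te$, \eqref{crude mass} then gives
\[
\cos^2\te\int_{\s_0-1}^{\s_0}\chi^2H_-\,d\s\le C\big(1+|\s_0|+|\log\cos\te|\big)\qquad\forall\,\s_0\le0 .
\]
So the last integral in \eqref{abel} is finite. Now apply Lemma \ref{integrated} to $g(\xi)=e^{\e\xi/2}\gamma(\xi+S)$. The right-hand side of \eqref{int ineq} is bounded uniformly in $\e$ and $S$. Moreover $0\le(g^2)'(\xi)\le Ce^{\e\s}$, and $(g^2)'(\xi)\to\e e^{\e\xi}\le\e e^{\e\s}$ as $S\to\infty$. We drop $H_+$ and let $S\to\infty$. Monotone and dominated convergence give \eqref{abel}.

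\medskip
\noindent\textbf{Step 2:} We now insert the sharper bound \eqref{H lower} in \eqref{abel}. By \eqref{av mass} and an integration by parts, $\e\int_{-\infty}^0e^{\e\s}m(e^\s)\,d\s\le C$. Thus the first three terms of \eqref{H lower} contribute $O(1)$, uniformly in $\e$. For the last one we use \eqref{Y bound} and the inequality $e^{\e\s}\sin\te\le e^{\e\xi}$. We obtain
\[
\mathcal I_\e\le C+2\e\,\mathcal I_\e .
\]
As $\mathcal I_\e$ is finite, $\mathcal I_\e\le2C$. The proposition follows on letting $\e\to0$.
\end{proof}

\section{The interior region: convergence to the ODE profile}\label{int}

We now remove the restriction to the exterior of the cone, and improve the topology.

\begin{thm}\label{int thm}
Assume \textup{(H)}. Then $w_\la\to0$ in $C^2_{\mathrm{loc}}(\{t<0\})$ as $\la\to0$.
\end{thm}

Theorem \ref{ext thm} leaves open the possibility of bubbles, or of unbounded energy, in the closed cone. We exclude these in several steps. Throughout, $M\ge2$ is arbitrary, constants may depend on $M$, and $\tau$ and $\la$ are so small that the sets we use lie in $\DD$.

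\subsection{Step 1: No concentration of mass}

\begin{lem}\label{L1}
As $\la\to0$, we have $w_\la\to0$ and $e^{w_\la}\to1$ in $L^1_{\mathrm{loc}}(\{t<0\})$.
\end{lem}

\begin{proof}
Let $\zeta\in C_0^\infty(\R^2)$ be nonnegative, equal to a positive constant on $B_M$, and such that $\int\zeta=1$. With $\tau=e^{-s}$, set
\[
\mu(s):=\int\zeta(y)\,w(-\tau,\tau y)\,dy,\qquad J(s):=\int\zeta(y)\,h\big(w(-\tau,\tau y)\big)\,dy .
\]
By Jensen's inequality, $J\ge h(\mu)$. We differentiate $\tau^2\mu=\int\zeta(x/\tau)w\,dx$ twice in $t$ and use \eqref{w eq}. This gives $\mu''-3\mu'+2\mu=2\mu+2J+f$, where $f$ collects the terms in which derivatives fall on $\zeta$. These are linear in $(w,w_t)$ and supported in $|x|\ge2\tau$. So by Theorem \ref{ext thm},
\[
\mu''-3\mu'=2J+f,\qquad\int_s^{s+1}|f|\to0\quad\text{as }s\to\infty .
\]
By Lemma \ref{crude}, $\mu\ge-Cs$ and $\int_s^{s+1}(|\mu|+J)\le Cs$. The homogeneous solution $e^{3s}$ is therefore absent, and
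\[
\mu'(s)=-\int_s^\infty e^{-3(s'-s)}(2J+f)(s')\,ds' .
\]
With $c_0=2e^{-6}$, it follows that as $s\to\infty$,
\begin{equation}\label{mu ineq}
\mu'(s)\le o(1),\qquad\mu(s+1)\le\mu(s)-c_0\int_{s+1}^{s+2}J+o(1).
\end{equation}

We claim that $\mu(s)\to0$. Fix $\delta>0$, and let $s_\delta$ be large. Suppose that $\mu(s)\le-\delta$ for some $s\ge s_\delta$. Then $\mu\le\mu(s)/2$ on $[s,s+2]$, so $J\ge c_\delta|\mu(s)|$ there. By \eqref{mu ineq}, $\mu(s+1)\le(1+\frac12c_0c_\delta)\mu(s)$. Iterating, we contradict $\mu\ge-Cs$.

Suppose instead that $\mu(s+2)\ge\delta$ for some $s\ge s_\delta$. Then $\mu\ge\delta/2$ on $[s,s+2]$, and \eqref{mu ineq} gives $\mu(s)\ge\mu(s+2)+\frac12c_0h(\delta/2)$. If this happened for arbitrarily large $s$, we could iterate backwards and find that $\mu$ is unbounded on $[s_\delta,s_\delta+2]$. This proves the claim.

Now \eqref{mu ineq} gives $\int_s^{s+1}J\to0$. Since $|z|+|e^z-1|\le\delta+C_\delta h(z)$ for every $\delta>0$, the lemma follows.
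\end{proof}

\subsection{Step 2: Boundedness of the energy}

\begin{lem}\label{H1}
The family $w_\la$ is bounded in $H^1_{\mathrm{loc}}(\{t<0\})$ as $\la\to0$.
\end{lem}

\begin{proof}
Take $g(\xi)=\gamma(\xi+S)$. For each $\te$, the function $(g^2)'(\xi)$ is nonnegative, bounded, and supported in a unit interval in $\s$. By Lemma \ref{L1}, the integral of $m(e^\s)$ over such an interval is bounded. Hence \eqref{H lower}, \eqref{Y bound} and Proposition \ref{diss} show that $\iint\chi^2(g^2)'H_-\,d\omega\le C$, uniformly in $S$. Lemma \ref{integrated} then gives
\[
\iint\chi^2(g^2)'|H|\,d\omega\le C .
\]
Choose $\te_1<\te_2<\frac\pi2$ with $\cos\te_1=1/M$. Integrating in $S$ over an interval of fixed length, we obtain
\[
\int_{\s_0-1}^{\s_0}\int_{\te_1}^{\te_2}|H|\,d\te\,d\s\le C
\]
for all sufficiently negative $\s_0$. In this range of $\te$,
\[
\frac12\int_{B_{M\tau}}|\na_{t,x}u|^2\le H-4\pi\bar w+\int_{B_r}e^u ,
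\]
and the last two terms are bounded in the mean by Lemma \ref{L1}. Thus $\na_{t,x}w_\la$ is bounded in $L^2_{\mathrm{loc}}$. Poincar\'e's inequality and Lemma \ref{L1} complete the proof.
\end{proof}

\subsection{Step 3: Uniform convergence}

\begin{claim}\label{L3}
As $\la\to0$, $e^{w_\la}\to1$ in $L^3([-2,-1]\times B_M)$.
\end{claim}

\begin{proof}
Let $w_n=w_{\la_n}$ with $\la_n\to0$. By Lemma \ref{H1} there are $t_n\in[-3,-2]$ such that $(w_n,\p_tw_n)(t_n)$ is bounded in $H^1\times L^2(B_{M+2})$. Let $v_n$ be the free wave whose data at $t_n$ are a bounded extension of these to $\R^2$. By the remark after Lemma \ref{onofri}, $e^{v_n(t)}$ is bounded in $L^4(B_{M+2})$, uniformly in $n$ and $t\in[t_n,-1]$.

On $\Gamma_n:=\{t_n\le t\le-1,\ |x|\le M-1-t\}$, the difference $z_n=w_n-v_n$ is the Duhamel integral of $2t^{-2}(e^{w_n}-1)$. By Lemma \ref{L1}, $\|z_n\|_{L^1(\Gamma_n)}\to0$, and so $\|v_n\|_{L^1(\Gamma_n)}\to0$. Hence $\|e^{v_n}-1\|_{L^3(\Gamma_n)}\to0$.

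As long as $|z_n|\le1$, we have $|e^{w_n}-1|\le|e^{v_n}-1|+2e^{v_n}|z_n|$. Using the $L^{3/2}$ bound for $G$, and taking norms on the sections of $\Gamma_n$, we get
\[
\|z_n(t)\|_\infty\le o(1)+C\int_{t_n}^t\|z_n(t')\|_\infty\,dt' .
\]
By Gronwall's inequality and continuity, $\|z_n\|_{L^\infty(\Gamma_n)}\to0$. The claim follows.
\end{proof}

Let $a(\tau):=\|e^{w(-\tau,\tau\,\cdot)}-1\|_{L^3(B_M)}$, so that $\int_\tau^{2\tau}a(\tau')\,d\tau'/\tau'\to0$. The set $\{|x|\le M|t|\}$ contains the backwards light cones of its points. We apply \eqref{duhamel} to $w$ from a fixed time $-\tau_0$, and use \eqref{G diff}. For $x,x'\in B_{M\tau}$ this gives
\[
|w(-\tau,x)-w(-\tau,x')|\le C\tau+C\int_\tau^{\tau_0}\Big(\frac\tau{\tau'}\Big)^{1/6}a(\tau')\,\frac{d\tau'}{\tau'}\to0\quad\text{as }\tau\to0 .
\]
This holds for every $M$, and we saw in Step 1 that the weighted mean $\mu$ tends to zero. Therefore
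\begin{equation}\label{C0}
\sup_{|x|\le M\tau}|w(-\tau,x)|\to0\quad\text{as }\tau\to0 .
\end{equation}

\subsection{Step 4: Conclusion of the proof of Theorem \ref{int thm}}

Let $A_\tau=\{\tau\le-t\le2\tau,\ |x|\le M|t|\}$. Let $N(\tau)$ be the supremum of $t^2|\p_v^2w|$ over $A_\tau$ and over unit vectors $v\in\R^{1+2}$. By interpolation and \eqref{C0},
\begin{equation}\label{interp}
\sup_{A_\tau}t^2|\na_{t,x}w|^2\le C\sup_{A_\tau}|w|\,\Big(N(\tau)+\sup_{A_\tau}|w|\Big)=o(1)\,(N(\tau)+1).
\end{equation}
Differentiating \eqref{w eq} twice, we have
\[
\Box\p_v^2w=\frac2{t^2}e^w\big(\p_v^2w+(\p_vw)^2\big)+2\p_v\Big(\frac2{t^2}\Big)e^w\p_vw+\p_v^2\Big(\frac2{t^2}\Big)(e^w-1).
\]
Thus, given $\e>0$, there is $\tau_1$ such that $\tau^4|\Box\p_v^2w(-\tau)|\le3N(\tau)+\e$ on $B_{M\tau}$ for all $\tau\le\tau_1$. By \eqref{duhamel}, on the same set,
\[
\tau^2|\p_v^2w(-\tau)|\le C_\e\tau^2+\tau^2\int_\tau^{\tau_1}\frac{\tau'-\tau}{\tau'^4}\big(3N(\tau')+\e\big)\,d\tau' .
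\]
Now $\tau^2\int_\tau^\infty(\tau'-\tau)\tau'^{-4}d\tau'=\frac16$. Hence $\sup_{[\tau,\tau_1]}N\le C_\e+\frac12\sup_{[\tau,\tau_1]}N$, so $N$ is bounded. The same inequality then gives $\limsup_{\tau\to0}N\le\frac12\limsup_{\tau\to0}N+\e$. So $N(\tau)\to0$, and together with \eqref{C0} and \eqref{interp} this proves Theorem \ref{int thm}. \qed

\section{Proofs of Theorems \ref{first}, \ref{main} and \ref{structure}}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

Definition \ref{ode def} is invariant under translations, Lorentz transformations and scaling. Indeed, with $\varrho=T(x)-t$, \eqref{ode asymp} says that $\varrho^2e^u/(\varrho_t^2-|\na\varrho|^2)\to2$. This limit does not change if $\varrho$ is replaced by another $C^1$ defining function of the surface.

We may therefore work in the coordinates of Section \ref{normal}. The blow-up surface is still the graph of a $1$-Lipschitz function $T$, and $T(0)=0$. Let $\e_0>0$ be a small absolute constant. By Theorem \ref{int thm} and a further scaling, we may assume that the disc $\{-1\}\times\overline{B_{100}}$ lies in $\Omega$, and that $w$ and its space-time derivatives of order at most two are bounded by $\e_0$ there. Set
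\[
\Gamma:=\{-1\le t\le10,\ |x|\le99-t\}.
\]
From now on, cones are truncated at $t=-1$, and $\phi_L$ is the free wave with the data of $\phi$ at $t=-1$. Lemma \ref{cont} remains valid for $p\in\Gamma$, since the discarded part of the cone is relatively compact in $\Omega$.

\medskip
\noindent\textbf{Step 1: Monotonicity.} Let $|v|\le4$ and $\phi=u_t+v\cdot\na u$. Then $\Box\phi=e^u\phi$, and $(\phi,\phi_t)=(2,2)+O(\e_0)$ in $C^1\times C^0$ at $t=-1$. By \eqref{poisson} and Lemma \ref{positivity},
\begin{equation}\label{monot}
\phi_L\ge1\ \text{ on }\Gamma,\qquad u_t+v\cdot\na u\ge1\ \text{ on }\Omega\cap\Gamma .
\end{equation}

Let $p\in\Omega$ with $t_p>-1$ and $|x_p|\le10$. For $k\le4$, consider the cones $C_k=\{t\ge-1,\ |x-x_p|\le k(t_p-t)\}\subset\Gamma$. The set of $k\in[1,4]$ with $C_k\subset\Omega$ contains $1$ and is open. It is also closed. Indeed, if $C_k\subset\Omega$ for all $k<k_*$, then $u\le u(p)$ on these cones by \eqref{monot}, and Lemma \ref{cont} gives $C_{k_*}\subset\Omega$. Thus $C_4\subset\Omega$, and consequently
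\begin{equation}\label{lip}
|T(x)-T(x')|\le\tfrac14|x-x'|\qquad\forall\,x,x'\in B_{10}.
\end{equation}

\medskip
\noindent\textbf{Step 2: Two-sided bounds.} With $\varrho=T(x)-t$, we claim that
\begin{equation}\label{two sided}
C^{-1}\le\varrho^2e^u\le C,\qquad C^{-1}\le\varrho\,u_t\le C\qquad\text{for }|x|\le5,\ -1\le t<T(x).
\end{equation}
By compactness and \eqref{monot}, only small $\varrho$ need be considered.

Let $p\in\Omega$ with $|x_p|\le9$, and let $\varrho=\varrho(p)$. The cylinder of radius and half-height $\varrho/4$ centered at $(t_p+\varrho/2,x_p)$ lies in $\Omega$, and $u\ge u(p)$ on it. If $(\varrho/4)^2e^{u(p)}\ge1$, then after scaling Lemma \ref{test} applies with $L=0$. In either case $\varrho^2e^{u(p)}\le C$.

For the lower bound, fix $|x_*|\le5$ and let $t_*=T(x_*)$. For $0<\rho\le t_*+1$ define
\[
K_\rho=K_\rho(x_*):=\{t_*-\rho\le t<t_*,\ |x-x_*|\le t_*-t\}.
\]
By \eqref{lip}, these cones lie in $\Omega\cap\{|x|\le9\}$, and $\varrho\simeq t_*-t$ on them. Given $\phi$, let $\phi^\rho$ be the free wave on $K_\rho$ with the data of $\phi$ at time $t_*-\rho$. Thus
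\begin{equation}\label{old}
\phi^\rho(t)=\phi_L(t)+\int_{-1}^{t_*-\rho}G(t-t')*\Box\phi(t')\,dt' .
\end{equation}
By \eqref{G diff} and the upper bound for $e^u$, the oscillation of $u^\rho$ on $K_\rho$ is at most
\[
C\rho+C\int_\rho^\infty(\rho/s)^{1/6}\,\frac{ds}s\le C_1 .
\]
Put $b=u(t_*-\rho,x_*)$. Then $u^\rho\le b+C_1$ on $K_\rho$. If we had $\rho^2e^{b+C_1+1}<2$, then \eqref{duhamel} and a continuity argument would give $u\le b+C_1+1$ on $K_\rho$, contrary to Lemma \ref{cont}. So $\rho^2e^b\ge C^{-1}$.

It remains to bound $u_t$. The function $\phi=u_{tt}+ku_t$ satisfies $\Box\phi=e^u\phi+e^uu_t^2$. By \eqref{monot}, $\phi_L\ge0$ on $\Gamma$ if the constant $k$ is large. Lemma \ref{positivity} shows that $e^{kt}u_t$ is nondecreasing in $t$. Hence, for a fixed $n\ge1$ and small $\varrho$,
\[
\frac{u(t,x)-u(t-n\varrho,x)}{Cn\varrho}\le u_t(t,x)\le C\,\frac{u(t+\varrho/2,x)-u(t,x)}\varrho .
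\]
By the bounds for $e^u$, the numerator on the right is bounded, and the one on the left is at least $1$ if $n$ is large. This proves \eqref{two sided}.

\medskip
\noindent\textbf{Step 3: Regularity of the surface.} Let $|x_*|\le1$, $j\in\{1,2\}$ and $\rho\le\frac12$. By \eqref{monot} and \eqref{old}, $(u_t\pm4\p_ju)^\rho\ge1$ on $K_\rho$. Let $I_\rho=[a_\rho,b_\rho]\subset[-\frac14,\frac14]$ be the smallest closed interval containing the values of $(\p_ju)^\rho/(u_t)^\rho$ on $K_\rho$.

\begin{claim}\label{contract}
On $K_\rho$ we have $\p_ju/u_t\in I_\rho$. Moreover, $I_{\rho/4}\subset I_\rho$ and $|I_{\rho/4}|\le(1-c)|I_\rho|$, with $c\in(0,1)$ independent of $x_*$ and $\rho$.
\end{claim}

\begin{proof}
The functions $\phi_1=\p_ju-a_\rho u_t$ and $\phi_2=b_\rho u_t-\p_ju$ solve $\Box\phi=e^u\phi$, and $\phi_i^\rho\ge0$ on $K_\rho$. By Lemma \ref{positivity}, $\phi_i\ge0$ on $K_\rho$. By \eqref{old}, $\phi_i^{\rho/4}\ge0$ on $K_{\rho/4}$. This proves the first two assertions.

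Let $Q=\{t_*-\rho\le t\le t_*-\frac34\rho,\ |x-x_*|\le\frac18\rho\}$. By \eqref{two sided}, $\iint_Qe^uu_t\ge c$. Since $\phi_1+\phi_2=|I_\rho|u_t$, there is an $i$ for which $\iint_Qe^u\phi_i\ge\frac c2|I_\rho|$. For $p\in K_{\rho/4}$ and $q\in Q$ we have $G(p-q)\ge1/(2\pi\rho)$. So \eqref{old} gives $\phi_i^{\rho/4}\ge c'|I_\rho|/\rho$ on $K_{\rho/4}$. On the other hand, by \eqref{old} and \eqref{two sided},
\[
(u_t)^{\rho/4}\le C+C\int_{\rho/4}^\infty s\cdot s^{-3}\,ds\le\frac C\rho .
\]
Thus $\phi_i^{\rho/4}\ge c''|I_\rho|\,(u_t)^{\rho/4}$, and one endpoint of the interval moves inwards by at least $c''|I_\rho|$.
\end{proof}

By iteration, there are $\alpha\in(0,1)$ and vectors $\ell(x_*)$ such that
\begin{equation}\label{ratio}
\Big|\frac{\na u}{u_t}+\ell(x_*)\Big|\le C\rho^\alpha\quad\text{on }K_\rho(x_*).
\end{equation}
If $|x_*-x_*'|=\delta$ is small, the cones $K_{3\delta}(x_*)$ and $K_{3\delta}(x_*')$ intersect. So $\ell\in C^\alpha(B_1)$. For large $k$, the equation $u(T_k(x),x)=k$ defines a smooth function $T_k$ on $B_1$. By \eqref{two sided} and \eqref{ratio}, $T_k\to T$ and $\na T_k=-\na u/u_t\to\ell$ uniformly. Therefore $T\in C^{1,\alpha}(B_1)$, $\na T=\ell$, and $|\na T|\le\frac14$.

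\medskip
\noindent\textbf{Step 4: The profile along the surface.} Let $x_n\to x_*$ in $\overline{B_{1/2}}$, let $\varrho_n\searrow0$, and write $\ell=\na T(x_*)$. Set
\[
u_n(t,x):=u\big(T(x_n)+\varrho_nt,\ x_n+\varrho_nx\big)+2\log\varrho_n .
\]
By \eqref{monot} and \eqref{two sided}, a subsequence converges locally uniformly on $\{t<\ell\cdot x\}$ to a locally Lipschitz solution $u_\infty$ of the equation. By \eqref{ratio}, $\na u_\infty=-\ell\,\p_tu_\infty$. Hence $u_\infty=V(\ell\cdot x-t)$, where for $s>0$,
\[
(1-|\ell|^2)V''=e^V,\qquad e^{V(s)}\simeq s^{-2},\qquad-V'(s)\simeq s^{-1}.
\]
The constant $\frac12(1-|\ell|^2)(V')^2-e^V$ is zero, as we see by letting $s\to\infty$. So $e^{-V/2}$ is affine with slope $(2(1-|\ell|^2))^{-1/2}$, and it vanishes at $s=0$. That is, $e^{V(s)}=2(1-|\ell|^2)s^{-2}$. Evaluating at $(t,x)=(-1,0)$, we find
\[
\varrho_n^2\,e^{u(T(x_n)-\varrho_n,\,x_n)}\to2\big(1-|\na T(x_*)|^2\big).
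\]
The sequences were arbitrary, so \eqref{ode asymp} holds uniformly on $B_{1/2}$. This proves Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{first}}

We return to the original coordinates. Each $x_0\in\Sigma$ satisfies \eqref{support} with $\ell=0$. So it is an ODE point, and $\na T(x_0)=0$. To prove \eqref{unif}, let $t_n\nearrow T_*$ and $x_n\to x_0$ in $K$. If $x_0\notin\Sigma$, both terms in \eqref{unif} tend to zero along $(t_n,x_n)$. If $x_0\in\Sigma$, their difference tends to zero by \eqref{ode asymp}, since $T_*-t_n\le T(x_n)-t_n$.

Finally, let $x_0\in\Sigma$. No Lorentz transformation is needed in Section \ref{normal}, so Theorem \ref{int thm} shows that $(T_*-t)u_t\to2$ uniformly on $|x-x_0|\le M(T_*-t)$. Hence $\liminf_{t\nearrow T_*}\|u_t(t)\|_{L^2(V)}^2\ge4\pi M^2$ for every $M$. \qed

\subsection{Proof of Theorem \ref{structure}}

The inequality ``$\le$'' in \eqref{T formula} holds because $T$ is $1$-Lipschitz. Conversely, fix $x$ and $t_1>T(x)$. As $T>0$, the set $\{y\mid T(y)+|y-x|\le t_1\}$ is compact. On it, the function $(t_1-T(y))^2-|y-x|^2$ attains a positive maximum $b^2$ at some $y_0$. Then
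\[
T(y)\ge t_1-\sqrt{b^2+|y-x|^2}\qquad\forall\,y\in\R^2,
\]
with equality at $y_0$. The right-hand side is smooth, and its gradient has length less than $1$. So \eqref{support} holds at $y_0$, and $y_0\in\RR$. Since $T(y_0)+|x-y_0|<t_1$, we obtain \eqref{T formula} by letting $t_1\searrow T(x)$.

The infimum in \eqref{T formula} is attained at some $y\in\overline\RR$. If $x\notin\overline\RR$, then $y\ne x$ and $T(x)=T(y)+|x-y|$. Thus $T$ increases with slope $1$ along the segment from $y$ to $x$, and $x$ is characteristic. \qed

\appendix

\section{Self-similar solutions in higher dimensions}

We prove Theorem \ref{d3} by shooting and counting intersections with a singular solution. The method is classical; compare \cite{JoL} for the elliptic problem and \cite{BMW} for waves with power nonlinearities. It suffices to treat $d=3$, since one can add variables on which $u$ does not depend.

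After a time translation, we look for $u=\log(2/t^2)+w(\rho)$ with $\rho=|x|/|t|$. The equation becomes
\begin{equation}\label{ss}
(1-\rho^2)\Big(w''+\frac2\rho w'\Big)+2(e^w-1)=0 .
\end{equation}
It has the singular solution $w_*=-2\log\rho$. Let $w_c$ be the smooth even solution with $w_c(0)=c$. The quantity $\frac12(1-\rho^2)(w_c')^2+2h(w_c)$ is nonincreasing. So $w_c$ exists on $[0,1)$ and $|w_c'|\le C(1-\rho)^{-1/2}$, locally uniformly in $c$. Hence $w_c(\rho)$ extends continuously to $(c,\rho)\in\R\times[0,1]$.

\begin{claim}
There is $c\ge1$ with $w_c(1)=0$.
\end{claim}

\begin{proof}
Suppose not. The zeros of $w_c-w_*$ in $(0,1)$ are simple, and they stay away from $0$ and $1$, locally uniformly in $c\ge1$. So their number is finite and independent of $c$. As $c\to\infty$, the functions $w_c(e^{-c/2}\,\cdot)-c$ converge locally uniformly to the radial solution of $\Delta V+2e^V=0$ in $\R^3$ with $V(0)=0$. The same rescaling leaves $w_*$ unchanged. Now $y(s)=V(e^s)+2s$ is a nonzero solution of $y''+y'+2(e^y-1)=0$. This damped oscillator tends to the origin, which is a focus. So $V-w_*$ changes sign infinitely often, and we have a contradiction.
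\end{proof}

Fix such a $c$, and write $w=w_c$ and $v=\rho w$. Then
\begin{equation}\label{v eq}
v''=\frac{2\rho\,(e^w-1)}{\rho^2-1}.
\end{equation}
Since $w=O((1-\rho)^{1/2})$, we have $v\in C^1([0,1])$. The function $\psi=\frac\rho2+\frac{1-\rho^2}4\log\frac{1+\rho}{1-\rho}$ is positive on $(0,1)$ and solves $(1-\rho^2)\psi''+2\psi=0$. Integrating $(\psi v'-\psi'v)'$, we find
\[
\frac12v'(1)=-\int_0^1\frac{2\rho\,\psi\,h(w)}{1-\rho^2}\,d\rho<0 .
\]
We solve \eqref{v eq} to the right of $\rho=1$, with the same value and slope, by a contraction in the norm $\sup|v|/(\rho-1)$. The resulting function is $C^1$ across $\rho=1$. If it is $C^k$, the right-hand side of \eqref{v eq} is $C^{k-1}$, so it is smooth by induction.

For $\rho>1$ we have $(\rho^2w')'=2\rho^2(e^w-1)/(\rho^2-1)$ and $w'(1)<0$. Hence $w$ stays negative, the right-hand side is locally bounded, and $w$ exists for all $\rho$. Thus $u$ is smooth on $\{t<0\}$, and $t^2e^{u(t,0)}=2e^c>2$. \qed

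\end{document}
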